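\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Lipschitz regularity for general two-phase conditions]{Lipschitz regularity for two-phase problems with an arbitrary monotone free boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Viscosity solutions of fully nonlinear two-phase problems with free boundary condition $u_\nu^+=G(u_\nu^-)$ are shown to be Lipschitz, in any dimension and for every nondecreasing unbounded $G$, when the operator is homogeneous, convex or concave, or more generally has a limit at infinity. An example in $\R^4$ shows that this fails for general uniformly elliptic operators.
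\end{abstract}

\maketitle

\section{Introduction}

We study the optimal regularity of viscosity solutions of
\be\label{fb}
\begin{cases}
\F(D^2u)=0 & \text{in } B_1\cap\{u\ne0\},\\
u_\nu^+=G(u_\nu^-) & \text{on } F(u):=\p\{u>0\}\cap B_1,
\end{cases}
\ee
where $B_1\subset\R^n$, $n\ge2$, and $u_\nu^\pm$ are the slopes of $u^\pm$ at the free boundary. The operator $\F$ is uniformly elliptic with constants $\lambda,\Lambda$, and $\F(0)=0$. Throughout the paper
$$G:(0,\infty)\to(0,\infty)\quad\text{is nondecreasing.}$$
It need not be continuous. Constants are \emph{universal} if they depend only on $n,\lambda,\Lambda$, and we write
$$\F_t(M):=t^{-1}\F(tM),\qquad t>0.$$

De Silva and Savin \cite{DS1} proved that $u$ is Lipschitz when $G'(t)$ is close to $1$ for all large $t$, or close to a positive constant if $\F$ is homogeneous of degree one. Our main result removes the assumption that $G$ is nearly linear.

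\begin{thm}\label{T1}
Assume that $G(t)\to\infty$ as $t\to\infty$. Viscosity solutions of \eqref{fb} are locally Lipschitz in each of the following cases:
\begin{enumerate}
\item[(a)] $\lim_{t\to\infty}\F_t(M)$ exists for every $M$. This holds if $\F$ is homogeneous of degree one, or convex, or concave.
\item[(b)] $\F$ is arbitrary and $\liminf_{t\to\infty}|G(t)/t-1|<\delta_1$, with $\delta_1>0$ universal.
\end{enumerate}
\end{thm}

Both cases come from one estimate, whose constants do not depend on $G$ and whose hypotheses involve a single point of its graph. It allows for two operators $\F^\pm$ with ellipticity constants $\lambda,\Lambda$ and $\F^\pm(0)=0$:
\be\label{fb2}
\F^\pm(D^2u)=0\quad\text{in }\{\pm u>0\},\qquad u_\nu^+=G(u_\nu^-)\quad\text{on }F(u).
\ee

\begin{thm}\label{T2}
There are universal $\delta,C>0$ with the following property. Let $u$ solve \eqref{fb2} in $B_1$. Suppose that for some $b>0$ and $a=G(b)$ we have $-\delta b\le u\le\delta a$ in $B_1$ and
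\be\label{order}
\F^+_a(M)\le\F^-_b(M)+\delta(1+\|M\|)\quad\text{for all }M.
\ee
Then $u$ is Lipschitz in $B_{1/2}$, with $|\nabla u^+|\le Ca$ and $|\nabla u^-|\le Cb$ there.
\end{thm}

For instance, if $|G(t)/t-1|\le\delta_1$ for $t\ge t_0$, we obtain for \eqref{fb}
\be\label{linear}
\|\nabla u\|_{L^\infty(B_{1/2})}\le C(\|u\|_{L^\infty(B_1)}+t_0).
\ee
This is the estimate of \cite[Theorem 1.1]{DS1}, with no condition on $G'$ or $G''$. For homogeneous $\F$, \eqref{linear} holds with constant $C\sigma^{-2}$ as soon as $\sigma t\le G(t)\le t/\sigma$ for $t\ge t_0$.

It is natural to ask whether Theorem \ref{T1} holds for all $\F$ and all $G$. In the plane, Caffarelli, De Silva and Savin \cite{CDS} proved Lipschitz regularity for arbitrary operators and any elliptic free boundary condition. In higher dimensions the answer is negative, even for linear $G$.

\begin{thm}\label{T3}
Let $n\ge4$ and $\alpha\in(0,1)$. For every sufficiently large $k$ there are an operator $\F$, with ellipticity constants depending only on $n$ and $\alpha$, and a viscosity solution $u$ of \eqref{fb} with $G(t)=kt$, such that $u(0)=0$ and $\sup_{B_r}u=cr^\alpha$ for all $r\le 1$, with $c>0$.
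\end{thm}

We do not know whether such an example exists for $n=3$, or for every $k\ne1$.

The idea behind Theorem \ref{T2} is to follow across scales the amount by which $v=u^+/a-u^-/b$ fails to be $1$-Lipschitz. If both phases contain segments on which the slope of $v$ is almost one, then $v$ is close to a linear function and a flatness theorem applies. Otherwise a two-point maximum principle shows that the defect decays. The same alternative classifies global Lipschitz solutions for all homogeneous operators (Theorem \ref{Liou}), which was done in \cite{DS2} for concave or convex ones.

For the Laplacian, Lipschitz regularity with general $G$ rests on the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}; see \cite{C}. The argument of \cite{DS1} avoids that formula by observing that the jump of the gradient disappears at large slopes. It was recently carried over to the $p$-Laplacian with a right-hand side by Ferrari and Lederman \cite{FL}, and to singular perturbations by Nascimento, Sobral and Teixeira \cite{NST}. We keep from \cite{DS1} the plan of iterating an alternative between decay and flatness. Our decay estimate uses the doubling of variables of Ishii and Lions \cite{IL}; two-point functions comparing values with distances are also familiar from sharp gradient bounds, see \cite{A}. Our flatness theorem follows the scheme of De Silva, Ferrari and Salsa \cite{DFS}, where $G$ is of class $C^1$.

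Section 2 contains the proofs of Theorems \ref{T1} and \ref{T2}. The flatness theorem that they require is proved in Section 3. Section 4 treats global solutions and the counterexample.

\section{The proof of Theorems \ref{T1} and \ref{T2}}

Let $\mathcal E$ be the class of operators with $\F(0)=0$ and
$$\lambda\|N\|\le\F(M+N)-\F(M)\le\Lambda\|N\|\quad\text{for }N\ge0.$$
It is invariant under $\F\mapsto\F_t$ and compact for locally uniform convergence. Its elements are $\Lambda$-Lipschitz, hence
\be\label{Ft}
|\F_t(M)-\F(M)|\le2\Lambda|1-1/t|\,\|M\|.
\ee
We denote by $\M^\pm$ the Pucci operators with constants $\lambda/n,\Lambda$, and by $\mathcal S$ the class of functions with $\M^-(D^2w)\le0\le\M^+(D^2w)$. We use freely the standard theory in \cite[Chapters 4, 5]{CC}: the Harnack and weak Harnack inequalities, the local maximum principle, boundary H\"older estimates, interior $C^{1,\alpha}$ estimates for $\F(D^2w)=0$, and the fact that differences and directional derivatives of solutions belong to $\mathcal S$.

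\begin{defn}
Let $u(x_0)=0$ and $p,q>0$. We say that $u$ is \emph{touched from below (above) at $x_0$ with slopes $(p,q)$} if $u\ge p\psi^+-q\psi^-$ (respectively $\le$) near $x_0$, for some $\psi\in C^2$ with $\psi(x_0)=0$, $|\nabla\psi(x_0)|=1$.

A continuous function $u$ is a \emph{viscosity solution} of \eqref{fb2} if the equations hold in the viscosity sense, every contact from below has $p\le G(q)$, and every contact from above has $p\ge G(q)$.
\end{defn}

This includes the solutions of \cite{DS1}. There the equation is also imposed in the interior of $\{u\le0\}$, so $u$ vanishes identically near any zero outside $F(u)$ and cannot be touched there.

Let
$$\Gamma:=\{(a,b):\ b>0,\ G(b^-)\le a\le G(b^+)\}$$
be the completed graph of $G$. It is a curve parametrized by $\tau=\log(ab)\in\R$, along which $\log a$ and $\log b$ are nondecreasing and $1$-Lipschitz. We call a solution \emph{normalized} if $(1,1)\in\Gamma$. For any $(a,b)\in\Gamma$,
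$$u_{a,b}:=u^+/a-u^-/b$$
is a normalized solution, with data $\F^+_a$, $\F^-_b$, $G(bt)/a$. By the monotonicity of $G$, a normalized solution satisfies
\be\label{P}
\begin{array}{l}
\text{there is no contact from below with slopes } p>1>q,\\
\text{and no contact from above with slopes } p<1<q.
\end{array}
\ee

We write $v\in\mathcal P$ if $v$ is continuous, solves $\F^\pm(D^2v)=0$ in $\{\pm v>0\}$ for some $\F^\pm\in\mathcal E$, and satisfies \eqref{P}. We write $v\in\mathcal P_\eps$ if in addition
\be\label{H}
\F^+(M)\le\F^-(M)+\eps(1+\|M\|)\quad\text{for all }M.
\ee
Both classes are preserved by $v\mapsto v(x_0+rx)/r$ for $r\le1$. They are also preserved by $v\mapsto-v$, which changes the operators into $-\F^\mp(-M)$.

Our first lemma rules out jumps. It is a variant of the barrier argument in \cite[Theorem 2.2]{DS1}.

\begin{lem}\label{jump}
Let $v\in\mathcal P$ in $B_9$ and $|y|=1$. If $v(y)-20\le v\le v(0)+20$ in $B_9$, then $v(0)-v(y)\le C$, with $C$ universal.
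\end{lem}

\begin{proof}
Assume $v(0)>v(y)$. After replacing $v$ by $-v(y+\cdot)$ and $y$ by $-y$ if necessary, we have $S:=v(0)\ge|v(y)|$, and the hypothesis holds in $B_8$. The functions $v^\pm$ are subsolutions for $\M^+$. Thus $W:=S+20-v^+\ge0$ is a supersolution for $\M^-$, with $W(0)=20$. If $v>0$ in $B_2$, the Harnack inequality for $W$ gives the conclusion. So let $d:=\operatorname{dist}(0,\{v\le0\})<2$, and suppose that $S$ is large.

By the weak Harnack inequality for $W$, $|\{v\le0\}\cap B_\rho|\le CS^{-c}\rho^n$ for all $\rho\le6$. The local maximum principle then gives
$$\sup_{B_{\rho/2}}v^-\le\sigma\sup_{B_\rho}v^-,\qquad \sigma:=CS^{-c}\le\tfrac12 .$$
Since $\sup_{B_6}v^-\le v^-(y)+20$ and $y\in B_3$, we get $\sup_{B_3}v^-\le40\sigma$. By iteration, $\sup_{B_\rho}v^-\le C\sigma\rho$ for $\rho\le3$. Also $v\ge cS$ in $B_{d/2}$ by the Harnack inequality.

Let $\psi=\frac dm\big((d/|x|)^m-1\big)$, with $m$ universal such that $\M^-(D^2\psi)>0$. For $S$ large, the maximum principle yields $v\ge2\psi$ in $\{d/2<|x|<d\}$, and $v\ge\psi/2$ in $\{d<|x|<3d/2\}\cap\{v<0\}$. Hence $2\psi^+-\frac12\psi^-$ touches $v$ from below at a zero on $\p B_d$, against \eqref{P}. So $S\le C$, and $v(0)-v(y)\le 2S$.
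\end{proof}

We measure the failure of $v$ to be $1$-Lipschitz by
$$E(r):=\frac1r\sup_{x,y\in B_r}\big(v(x)-v(y)-|x-y|\big)\ \ge0 .$$
In the next statement $\bar\eps$ is the universal constant of Theorem \ref{flat}.

\begin{prop}\label{main}
There is a universal $\eps_0>0$ such that if $0<\eps\le\eps_0$, $v\in\mathcal P_\eps$ in $B_1$, $v(0)=0$ and $E(1)\le\eps$, then one of the following holds:
\begin{enumerate}
\item[(i)] $|v-x\cdot\nu|\le\bar\eps$ in $B_1$ for some unit vector $\nu$;
\item[(ii)] $E(\rho)\le\eps/2$ for some $\rho\in[\eps_0,1/2]$.
\end{enumerate}
\end{prop}

The proof relies on a two-point estimate.

\begin{lem}\label{key}
There is a universal $C_0$, and for each $\mu\in(0,1)$ there are $\kappa,\eps_1>0$, such that the following holds. Let $0<\eps\le\eps_1$ and let $v\in C(\overline B_1)$ belong to $\mathcal P_\eps$, with $v(0)=0$ and $E(1)\le\eps$. Assume that for $x,y\in B_1$
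\be\label{thin}
v(x)-v(y)\ge|x-y|\quad\Longrightarrow\quad v^-(y)-v^-(x)\le\kappa .
\ee
Then
$$v(x)-v(y)\le|x-y|+C_0\,\eps\,\big(|v(x)|^{3/2}+\mu\big)\qquad\text{for }x,y\in B_{1/2}.$$
\end{lem}

\begin{proof}
Constants denoted by $C'$ may depend on $\mu$, and $\eps$ is small depending on them. Note that $|v|\le2$.

\smallskip
\emph{Step 1: the barrier.} Let $K\ge1$ be a universal constant, fixed in Step 4. Set
$$\theta=\frac\mu{2K},\qquad N=\frac K\theta,\qquad\kappa=\frac\mu{4N}.$$
For $-2\le t\le s\le2$ define
$$\phi(s,t)=K\phi_0(s^+,t^+)-N\min\{t^--s^-,2\kappa\}^2+\mu(6-|s|-|t|),$$
where
$$\phi_0(s,t)=(s-t)\sqrt{s+t+\theta^2}-\tfrac18(s-t)^2 .$$
Since $\phi_0\ge0$ and $4N\kappa^2\le\mu$,
\be\label{phi1}
\mu\le\phi\le2K|s|^{3/2}+7\mu .
\ee
We record two properties of $\phi$ at points with $s>t$ and $t^--s^-\le\kappa$. First, it has concave corners on the axes:
\be\label{phi2}
\pm\phi_s(0^\pm,t)\le-\mu/2,\qquad\pm\phi_t(s,0^\pm)\le-\mu/2 .
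\ee
Indeed $\phi_s(0^+,t)=K\theta-\mu$, $\phi_s(0^-,t)=\mu-2N|t|$ and $\phi_t(s,0^-)=\mu$, while $\phi_t(s,0^+)\le-\mu$ because $\p_t\phi_0(s,0)\le-\frac12\sqrt s+\frac s4\le0$. Second, off the axes $\phi$ is smooth, $|D^2\phi|\le C'$, and
\be\label{phi3}
(\p_s+\p_t)^2\phi\le0,\qquad(\p_s-\p_t)^2\phi\le-K .
\ee
For $t>0$ these derivatives are $-K(s-t)(s+t+\theta^2)^{-3/2}$ and $-K$. For $s<0$ they are $0$ and $-8N$. For $s>0>t$ both equal $K\p_{ss}\phi_0(s,0)-2N\le K/\theta-2N=-N$.

To localize we use
$$\zeta(x,s)=\Big[\big(16|x|^2+4e^{-8|s|}-8\big)^+\Big]^3 .$$
It vanishes for $|x|\le1/2$, is at least $1$ for $|x|\ge3/4$, and satisfies
\be\label{zeta}
\pm\zeta_s(x,0^\pm)\le-|\nabla_x\zeta(x,0)|\qquad\text{for }|x|\le1 .
\ee
Finally let $\omega(r)=r-\frac{\mu\eps}{10}r^{3/2}$. On $(0,2]$ we have $\omega\ge r-\mu\eps/2$ and $1-\mu\eps/4\le\omega'\le1$. Put
$$Z(x,y,s,t)=\phi(s,t)+\zeta(x,s)+\zeta(y,t),$$
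$$\Phi(x,y)=v(x)-v(y)-\omega(|x-y|)-\eps Z(x,y,v(x),v(y)).$$
By \eqref{phi1} it suffices to prove $\Phi\le0$ on the compact set $\{v(x)\ge v(y)\}\subset\overline B_1\times\overline B_1$.

Suppose that $\Phi$ has a positive maximum at $(\bar x,\bar y)$. Write $\bar s=v(\bar x)$, $\bar t=v(\bar y)$, $r=|\bar x-\bar y|$. Then
\be\label{max}
r+\eps\ \ge\ \bar s-\bar t\ >\ r+\mu\eps/2+\eps\zeta(\bar x,\bar s)+\eps\zeta(\bar y,\bar t).
\ee
Hence $\bar s>\bar t$, $r>0$ and $\bar x,\bar y\in B_{3/4}$. Moreover $\bar t^{\,-}-\bar s^{\,-}\le\kappa$ by \eqref{thin}.

\smallskip
\emph{Step 2: $r\ge c\mu\eps$.} Since $Z$ is $C'$-Lipschitz, comparing $\Phi(\bar x,\bar y)$ with $\Phi(x,\bar y)$ when $v(x)>\bar s$, and with $\Phi(\bar x,x)$ when $v(x)<\bar t$, gives
$$\bar t-2|x-\bar y|\le v(x)\le\bar s+2|x-\bar x|\quad\text{in }B_1 .$$
If $r\le1/36$, Lemma \ref{jump} applies to $v(\bar x+rx)/r$ and gives $\bar s-\bar t\le Cr$. The claim follows from \eqref{max}.

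\smallskip
\emph{Step 3: $\bar s\ne0$ and $\bar t\ne0$.} Suppose $\bar t=0$. Near $\bar y$, the inequality $\Phi(\bar x,y)\le\Phi(\bar x,\bar y)$ reads $g(y,v(y))\ge\psi(y)$, where
\begin{align*}
g(y,t)&=t+\eps\big(Z(\bar x,y,\bar s,t)-Z(\bar x,y,\bar s,0)\big),\\
\psi(y)&=\omega(r)-\omega(|\bar x-y|)-\eps\big(\zeta(y,0)-\zeta(\bar y,0)\big).
\end{align*}
The function $\psi$ is $C^2$ and vanishes at $\bar y$. The number $\ell:=|\nabla\psi(\bar y)|$ differs from $1$ by at most $\eps(\mu/4+|\nabla_x\zeta(\bar y,0)|)$. By \eqref{phi2} and \eqref{zeta},
$$g_t(\bar y,0^+)<\ell<g_t(\bar y,0^-).$$
So $g(y,t)\le\ell\,(t^+/p-t^-/q)$ near $(\bar y,0)$, for some $p>1>q>0$. Then $v\ge p(\psi/\ell)^+-q(\psi/\ell)^-$ near $\bar y$, contradicting \eqref{P}. If $\bar s=0$, the same argument in the variable $x$ produces a contact from above with $p<1<q$.

\smallskip
\emph{Step 4: use of the equations.} By Step 3, $v$ is $C^1$ near $\bar x$ and $\bar y$, and $Z$ is $C^2$ near $(\bar x,\bar y,\bar s,\bar t)$. Let $\xi=x-\bar x$, $\eta=y-\bar y$. Expanding $Z$ to second order,
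$$\Phi=p\,v(x)-q\,v(y)-\omega(|x-y|)-l(\xi,\eta)-\tfrac\eps2Q(\xi,\eta)+o(|\xi|^2+|\eta|^2).$$
Here $p=1-\eps Z_s$ and $q=1+\eps Z_t$ are constants, $l$ is affine, and $Q$ is the Hessian form of $Z$ evaluated on $(\xi,\eta,\nabla v(\bar x)\cdot\xi,\nabla v(\bar y)\cdot\eta)$. With $e=(\bar x-\bar y)/r$, the condition $\nabla\Phi=0$ gives
$$|p-1|+|q-1|+|\nabla v(\bar x)-e|+|\nabla v(\bar y)-e|\le C'\eps .$$

Let $\F^1,\F^2$ be the operators of the phases containing $\bar x,\bar y$. The theorem on sums \cite[Theorem 3.2]{CIL} provides symmetric matrices $X,Y$ with
$$\F^1(X/p)\ge0\ge\F^2(Y/q)$$
and $\operatorname{diag}(X,-Y)$ bounded above by the Hessian of $\omega(|x-y|)+\frac\eps2Q$ plus $\eps I$. Thus for all $\xi,\eta$,
\be\label{sums}
\begin{aligned}
X\xi\cdot\xi-Y\eta\cdot\eta\le{}&\omega''(r)\big((\xi-\eta)\cdot e\big)^2+\tfrac1r|(\xi-\eta)^\perp|^2\\
&+\eps\big((\xi\cdot e)\p_s+(\eta\cdot e)\p_t\big)^2\phi+C_1\eps(|\xi|^2+|\eta|^2),
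\end{aligned}
\ee
where $\perp$ is the projection on $e^\perp$. The constant $C_1$ comes from $\zeta$ and from errors of size $C'\eps\le 1$, so it does not depend on $K$ or $\mu$.

Taking $\xi=\eta$, and then $\xi=-\eta=e$, we find from \eqref{phi3} that
\be\label{gain}
P:=Y-X+2C_1\eps I\ge0,\qquad\|P\|\ge K\eps+\tfrac3{10}\mu\eps\,r^{-1/2}.
\ee
Next we bound $X$ in terms of $P$, as in \cite{IL}. Let $\eta$ be a unit eigenvector of $X$ with eigenvalue $\pm\|X\|$, and let $\xi=(1\pm h)\eta$ with $h=\eps^{3/4}$. Then \eqref{sums} gives $h\|X\|-\|P\|\le h^2/r+C'\eps$. By Step 2 and \eqref{gain}, $h^2/r\le C'\eps r^{-1/2}\le C'\|P\|$. Therefore
$$\eps\|X\|\le C'\eps^{1/4}\|P\|.$$
Since $\bar s>\bar t$, either $\F^1=\F^2$ or $(\F^1,\F^2)=(\F^+,\F^-)$. In both cases \eqref{H} and ellipticity yield
\begin{align*}
0\le\F^1(X/p)&\le\F^2(X/q)+\eps+C'\eps\|X\|\\
&\le\F^2(Y/q)-\tfrac\lambda2\|P\|+(4\Lambda C_1+1)\eps+C'\eps^{1/4}\|P\|\\
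&\le\big(4\Lambda C_1+1-\tfrac\lambda4K\big)\eps .
\end{align*}
This is a contradiction if $K$ is a large universal constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Suppose that the statement fails for $\eps_0=1/k$, with $v_k$ and $\eps_k\le1/k$. Along a subsequence the operators converge, and $v_k$ converges uniformly in $B_1$ to a $1$-Lipschitz function $v$. It satisfies $v(0)=0$ and solves the limiting equations in $\{\pm v>0\}$.

Call $v^+$ \emph{extremal in $B_r$} if $|v^+(x)-v^+(y)|=|x-y|$ for two distinct points of $B_r$, and likewise for $v^-$. If $v^+$ is extremal in $B_r$, then $v_e=1$ at some point of $B_r\cap\{v>0\}$, for a unit vector $e$. As in \cite[Lemma 3.1]{DS2}, the strong maximum principle for $v_e\le1$ gives $\nabla v\equiv e$ in that component of $\{v>0\}$. It follows that $v=x\cdot e-h$ in all of $B_1\cap\{x\cdot e>h\}$, for some $0\le h<r$. We distinguish two cases.

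\smallskip
\emph{Case 1: both $v^+$ and $v^-$ are extremal in every $B_r$.} Letting $r\to0$ we find unit vectors $e,e'$ with $v=x\cdot e$ in $\{x\cdot e>0\}$ and $v=x\cdot e'$ in $\{x\cdot e'<0\}$. These half-balls are disjoint, so $e=e'$. Then $v_k$ satisfies (i) for large $k$, a contradiction.

\smallskip
\emph{Case 2: one of them is not extremal in some $B_{2r}$, $r<1/2$.} Replacing $v_k$ by $-v_k$ if necessary, we assume it is $v^-$. Then for every $\kappa>0$, the function $\tilde v_k(x)=v_k(rx)/r$ satisfies \eqref{thin} for large $k$. Otherwise we would obtain distinct $x,y\in\overline B_r$ with $v(x)-v(y)=|x-y|$ and $v(y)<0$, and $v^-$ would have slope one on a part of the segment $[x,y]$.

Fix $s<1/2$ and apply Lemma \ref{key} to $\tilde v_k$, with $\eps=\eps_k/r$ and $\mu=s^{3/2}$. For large $k$ we have $|\tilde v_k|\le2s$ in $B_s$, and so $v_k$ satisfies
$$E(sr)\le4C_0\,s^{1/2}\,\eps_k/r .$$
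If $s$ is small depending on $r$, this gives (ii) for large $k$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\delta=\eps_0/8$. Given a zero $x_0\in B_{3/4}$ of $u$, the function $v(x)=4u_{a,b}(x_0+x/4)$ is a normalized solution in $\mathcal P_{\eps_0}$, with $E(1)\le\eps_0$. We apply Proposition \ref{main} repeatedly, always with $\eps=\eps_0$. As long as (ii) occurs we obtain radii $r_0=1$, $r_{j+1}\in[\eps_0r_j,r_j/2]$, with $E(r_j)\le\eps_0$, hence $|v|\le2r_j$ in $B_{r_j}$. If (i) occurs for $v(r_jx)/r_j$, Theorem \ref{flat} gives $|v(x)|\le C|x|$ in $B_{r_j}$. Whether or not the process stops, $|v(x)|\le C|x|$ in $B_1$.

Thus $|u_{a,b}(x)|\le C|x-x_0|$ in $B_{1/4}(x_0)$ for each such $x_0$, and $|u_{a,b}|\le\delta$ in $B_1$. Interior estimates give $|\nabla u_{a,b}|\le C$ in $B_{1/2}\cap\{u\ne0\}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
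The statement is local and its hypotheses are invariant under $u\mapsto u(x_0+rx)/r$, so we may assume $u$ bounded. Since $G\to\infty$, it suffices to verify \eqref{order} for arbitrarily large $b$.

In case (a), $\F_t$ converges uniformly on $\{\|M\|\le1\}$ to a homogeneous operator $\F_\infty$. For $\|M\|\ge1$ we have $\F_t(M)=\|M\|\F_{t\|M\|}(M/\|M\|)$. Hence $|\F_t(M)-\F_\infty(M)|\le o(1)(1+\|M\|)$ uniformly in $M$, and \eqref{order} holds for all large $b$. If $\F$ is convex or concave, the limit exists because $\F_t(M)$ is bounded and monotone in $t$.

In case (b), \eqref{Ft} gives $|\F_a(M)-\F_b(M)|\le2\Lambda|a/b-1|\,\|M\|$, and we take $\delta_1=\min\{\frac12,\frac\delta{2\Lambda}\}$. The choice $b=t_0+2\|u\|_{L^\infty}/\delta$ yields \eqref{linear}. For its homogeneous variant take $b=t_0+\|u\|_{L^\infty}/(\sigma\delta)$.
\end{proof}

\section{Flatness results}

In this section $\F^\pm\in\mathcal E$ are unrelated, and only the definitions of Section 2 are used. The point of the next theorem is that its constants do not depend on $G$.

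\begin{thm}\label{flat}
There are universal $\bar\eps,\gamma,C>0$ such that if $v$ is a normalized solution of \eqref{fb2} with $v(0)=0$ and $|v-x_n|\le\bar\eps$ in $B_1$, then
$$|v(x)-a(x\cdot\nu)^++b(x\cdot\nu)^-|\le C|x|^{1+\gamma}\quad\text{in }B_1$$
for some $(a,b)\in\Gamma\cap[\frac12,2]^2$ and some unit vector $\nu$.
\end{thm}

\subsection{The transmission problem}
Since $G$ is only monotone, linearization leads to a transmission condition which is nonlinear and may be degenerate. Let $L=\{x_n=0\}$, and let $g:\R\to\R$ be nondecreasing and $1$-Lipschitz. Writing $w_n^\pm$ for the one-sided derivatives $\p_nw$, we consider
\be\label{tr}
\F^\pm(D^2w)=0\ \text{ in }B_1\cap\{\pm x_n>0\},\qquad w_n^+=g(w_n^++w_n^-)\ \text{ on }L .
\ee
We do not assume continuity across $L$. A \emph{solution} is a function $w$ solving the equations off $L$, together with bounded extensions $\underline w\le\overline w$ to $B_1$, respectively lower and upper semicontinuous, with the following property. If
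$$P(x')+px_n^+-qx_n^-,\qquad P\text{ a quadratic polynomial},$$
touches $\underline w$ from below at a point of $L$, then $p\le g(p+q)$. If it touches $\overline w$ from above at a point of $L$, then $p\ge g(p+q)$.

Fix a universal $A\ge1$ with $\M^+\big(D^2(|x'|^2-Ax_n^2)\big)<0$.

\begin{lem}\label{cyl}
Let $w$ solve \eqref{tr}, $h\in L$, and $z=\overline w(\cdot+h)-\underline w$. Let $D=\{|x'-x_0'|<R,\ |x_n|<\kappa\}$, with $\overline D$ and $\overline D+h$ contained in $B_1$. Suppose that $z\le m$ on $\overline D\cap\{|x_n|=\kappa\}$ and $z\le m+M$ in $\overline D$, where $M\ge0$. Then
$$z\le m+AM\kappa^2/R^2\quad\text{on the axis }D\cap\{x'=x_0'\}.$$
\end{lem}

\begin{proof}
We begin with an observation. Suppose that a quadratic polynomial $P(x')$ touches $\underline w|_L$ from below at a point, say $0$. Then the one-sided derivative
$$p_*=\lim_{t\to0^+}\frac{w(te_n)-\underline w(0)}t\in(-\infty,\infty]$$
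exists, and for each $p<p_*$ we have $w\ge P+px_n$ near $0$ in $\{x_n>0\}$. Indeed, $U=w-P$ satisfies the Pucci inequalities with bounded right-hand side, and has nonnegative lower limits on $L$ near $0$. The usual boundary barrier shows that $c(t):=\inf_{B_t\cap\{x_n>0\}}U/x_n$ is finite for small $t$. It increases to a limit $p_*$ as $t\downarrow0$. The Harnack inequality and the Hopf barrier, applied to $U-c(2t)x_n\ge0$, give
$$0\le U(te_n)/t-c(2t)\le C\big(c(t)-c(2t)\big)+C_Pt .$$
Hence $U(te_n)/t\to p_*$, which proves the observation. It applies equally in $\{x_n<0\}$, and to $-\overline w$.

Now we may assume $M>0$. For $\iota>0$ let
$$\varphi=m+\frac M{R^2}\big(|x'-x_0'|^2+A(\kappa^2-x_n^2)\big)+\iota(\kappa-|x_n|).$$
We have $z\le\varphi$ on $\p D$, and it suffices to prove this in $D$. If it fails, we maximize
$$\overline w(x+k)-\underline w(x)-\varphi(x)-j|k-h|^2$$
over $x\in\overline D$ and $k$ in a small closed neighborhood of $h$ in $L$. By upper semicontinuity, for large $j$ the maximum occurs at an interior point $(\bar x,\bar k)$. Off $L$ we have $w(\cdot+\bar k)-w\in\mathcal S$ and $\M^+(D^2\varphi)<0$, so $\bar x\in L$.

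Varying $k$ shows that a quadratic polynomial touches $\overline w|_L$ from above at $\bar x+\bar k$. Varying $x\in L$ with $x+k$ fixed shows that one touches $\underline w|_L$ from below at $\bar x$. Let $(p_1,q_1)$ and $(p_2,q_2)$ be the one-sided derivatives $(w_n^+,w_n^-)$ given by the observation at these two points. We have $p_1,q_2<\infty$ and $p_2,q_1>-\infty$. Varying $x_n$ gives $p_1-p_2\le-\iota$ and $q_1-q_2\ge\iota$.

By the observation, every $(p,q)\in(p_1,p_2)\times(q_2,q_1)$ occurs both for a test function touching $\overline w$ from above and for one touching $\underline w$ from below. So $p=g(p+q)$ on a nonempty open rectangle, which is impossible.
\end{proof}

\begin{prop}\label{linreg}
Let $w$ solve \eqref{tr} with $-1\le\underline w\le\overline w\le1$. Then $\underline w=\overline w$, and
\be\label{exp}
|w(x)-w(0)-\xi\cdot x'-px_n^++qx_n^-|\le C|x|^{1+\gamma}\quad\text{in }B_{1/4},
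\ee
where $|\xi|+|p|+|q|\le C$, $p=g(p+q)$, and $C,\gamma>0$ are universal.
\end{prop}

\begin{proof}
Lemma \ref{cyl} with $h=0$, $m=0$, $M=2$ and $\kappa\to0$ gives $\underline w=\overline w$.

\smallskip
\emph{Step 1: tangential Lipschitz bound.} Let $h\in L$, $|h|\le1/8$, and $f(r)=\sup_{B_r}z^+$. By interior estimates, $z\le C|h|/|x_n|$ in $B_{3/4}$. For $\frac12\le r<r'\le\frac34$ we use this bound where $|x_n|\ge\kappa:=c(r'-r)$. Elsewhere we use Lemma \ref{cyl} with $R=(r'-r)/2$. For $c$ small and universal this gives
$$f(r)\le\tfrac12f(r')+C|h|/(r'-r).$$
The standard iteration yields $f(1/2)\le C|h|$. Thus $|w_i|\le C$ in $B_{1/2}\setminus L$ for $i<n$.

\smallskip
\emph{Step 2: decay of oscillation.} Let $\omega(r)=\max_{i<n}\operatorname{osc}_{B_r\setminus L}w_i$. We claim that $\omega(\kappa r)\le(1-c/2)\,\omega(r)$ for $r\le\frac12$, with $\kappa,c>0$ universal. Rescaling, multiplying by a positive constant and subtracting a linear function of $x'$ preserve the form of \eqref{tr}. So we may assume $r=1$, $\omega(1)=1$, and $|w_i|\le\frac12$ in $B_1\setminus L$ for all $i<n$.

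Fix $i$ and let $V(x)=4\big(w(x+e_i/4)-w(x)\big)$, an average of $w_i$. This function is continuous, bounded by $\frac12$, in $\mathcal S$ on both sides of $L$, and universally Lipschitz on $L$. By the boundary H\"older estimate, $|V(\pm\kappa e_n)-V(0)|\le\frac14$ for a small universal $\kappa$. We also require $\kappa\le\frac18$ and $16A\kappa^2\le\frac12$.

Suppose $V(0)\le0$. Then $w_i\le\frac14$ somewhere on \emph{each} of the two segments $[\pm\kappa e_n,\pm\kappa e_n+e_i/4]$. The Harnack inequality for $\frac12-w_i$ gives $w_i\le\frac12-c$ on $\{|x'|\le\frac12,\ |x_n|=\kappa\}$. Apply Lemma \ref{cyl} with $h=te_i$, $m=(\frac12-c)t$, $M=ct$, $R=\frac14$, and let $t\to0^+$. We obtain $w_i\le\frac12-\frac c2$ in $B_\kappa\setminus L$. If $V(0)\ge0$ we obtain in the same way $w_i\ge-\frac12+\frac c2$. The claim follows.

\smallskip
\emph{Step 3: conclusion.} By Step 2, $|w(x',0)-w(0)-\xi\cdot x'|\le C|x'|^{1+\gamma}$ for some $|\xi|\le C$. We now use the pointwise boundary estimate \cite{LZ}: for $\gamma$ small and universal, if $U\in\mathcal S$ in a unit half-ball is continuous up to $L$, $|U|\le1$ and $|U(x',0)|\le|x'|^{1+\gamma}$, then $|U-px_n|\le C|x|^{1+\gamma}$ for some $|p|\le C$. Applied on both sides of $L$, it gives \eqref{exp}.

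Suppose that $p-\iota>g(p+q)$ for some $\iota>0$, and let
$$\varphi=w(0)+\xi\cdot x'+(p-\iota)x_n^+-(q+\iota)x_n^-+\frac\iota{2Ar}(Ax_n^2-|x'|^2).$$
On $\p B_r$ we have $w-\varphi\ge\iota r/(2A)-Cr^{1+\gamma}>0$ for small $r$. So $w-\varphi$ has an interior minimum. It cannot lie off $L$, where $\M^-(D^2\varphi)>0$, nor on $L$, by the transmission condition. Hence $p\le g(p+q)$. The opposite inequality is symmetric.
\end{proof}

\subsection{Improvement of flatness}

\begin{lem}\label{improve}
There are universal $\bar\eps,\rho,C$ such that if $v$ is a normalized solution with $v(0)=0$ and $|v-x_n|\le\eps\le\bar\eps$ in $B_1$, then
$$|v_{a,b}-x\cdot\nu|\le\eps\rho/2\quad\text{in }B_\rho$$
for some $(a,b)\in\Gamma$ and some unit vector $\nu$ with $|a-1|+|b-1|+|\nu-e_n|\le C\eps$.
\end{lem}

\begin{proof}
Fix $\rho<1/4$ with $C\rho^\gamma\le1/4$, for the constants in \eqref{exp}. Suppose the lemma fails for solutions $v_k$ with $\eps_k\to0$, and let $w_k=(v_k-x_n)/\eps_k$. The completed graphs consist of the points
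$$\big(a_k(\tau),b_k(\tau)\big)=\big(e^{\eps_kg_k(\tau)},\,e^{\eps_k(\tau-g_k(\tau))}\big),\qquad\tau\in\R,$$
with $g_k$ nondecreasing, $1$-Lipschitz and $g_k(0)=0$. Along a subsequence, $g_k\to g$, the operators $(\F_k^\pm)_{\eps_k}$ converge, and $w_k\to w$ locally uniformly off $L$. Let $\overline w,\underline w$ be the upper and lower half-relaxed limits of $w_k$. We claim that they give a solution of \eqref{tr}. Only the condition on $L$ needs proof.

Suppose that $P+px_n^+-qx_n^-$ touches $\underline w$ from below at $x_0\in L$, with $p>g(p+q)$. Replace $(p,q)$ by $(p-\iota,q+\iota)$ and $P$ by $P-|x'-x_0'|^2+Mx_n^2$, with $\iota$ small and $M$ large. Then still $p>g(p+q)$, the contact is strict in a small closed ball $\overline B$ around $x_0$, $\M^-(D^2P)>0$, and $\p_nP(x_0)=0$. Let
$$\psi=x_n+\eps_k(P+c),\qquad V_{k,c}=(1+\eps_kp)\psi^+-(1+\eps_kq)\psi^- .$$
Then $(V_{k,c}-x_n)/\eps_k\to P+c+px_n^+-qx_n^-$ uniformly for $|c|\le1$. Let $c_k$ be the largest $c$ with $V_{k,c}\le v_k$ in $\overline B$. Along a subsequence $c_k\to0$, and the contact points $x_k$ tend to $x_0$. Since $\M^-(D^2\psi)>0$, we must have $v_k(x_k)=0$. As $|\nabla\psi(x_k)|=1+o(\eps_k)$, the slopes of the contact are
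$$1+\eps_kp+o(\eps_k)>a_k(p+q),\qquad1+\eps_kq+o(\eps_k)<b_k(p+q).$$
This contradicts the free boundary condition. Contacts from above are treated in the same way, and the claim is proved.

By Proposition \ref{linreg}, $w_k\to w$ locally uniformly in $B_1$, and \eqref{exp} holds with $w(0)=0$. With $\xi,p,q$ from \eqref{exp}, take $(a,b)=(a_k(p+q),b_k(p+q))$ and $\nu=(\eps_k\xi,1)/|(\eps_k\xi,1)|$. Since $p=g(p+q)$,
$$(v_k)_{a,b}-x\cdot\nu=\eps_k\big(w-\xi\cdot x'-px_n^++qx_n^-\big)+o(\eps_k).$$
So $v_k$ satisfies the conclusion for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
The function $v_{a,b}(\rho x)/\rho$ is again a normalized solution, so Lemma \ref{improve} can be iterated. We get $(a_j,b_j)\in\Gamma$ and $\nu_j$ with $|v_{a_j,b_j}-x\cdot\nu_j|\le2^{-j}\bar\eps\rho^j$ in $B_{\rho^j}$. The increments of $\log a_j$, $\log b_j$ and $\nu_j$ are at most $C2^{-j}\bar\eps$. For $\bar\eps$ small, their limits give the theorem, with $\gamma$ now defined by $\rho^\gamma=1/2$.
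\end{proof}

\section{Global solutions and a counterexample}

\subsection{Global solutions}
The following result removes the concavity assumption from \cite[Theorem 1.1]{DS2}.

\begin{thm}\label{Liou}
Let $\F\in\mathcal E$ be homogeneous of degree one, and let $u$ be a globally Lipschitz solution of \eqref{fb} in $\R^n$ with $u(0)=0$. Then either $u\ge0$, or $u=a(x\cdot\nu)^+-b(x\cdot\nu)^-$ with $(a,b)\in\Gamma$ and $|\nu|=1$.
\end{thm}

\begin{proof}
Contacts from above have $q\le\|\nabla u\|_{L^\infty}$. So we may add $(t-\|\nabla u\|_{L^\infty})^+$ to $G$ and assume $G\to\infty$. Let $v_\tau=u_{a,b}$, where $(a,b)\in\Gamma$ and $\tau=\log(ab)$. It is $1$-Lipschitz for large $\tau$. If this holds for all $\tau$, then $u^-\equiv0$, since $b\to0$ as $\tau\to-\infty$. Otherwise, by continuity, there is $\tau$ for which $v=v_\tau$ has Lipschitz constant in $(1,1+\eps_0/2]$. Then $E(R)\le\eps_0$ for all $R$, and $v(Rx)/R\in\mathcal P_\eps$ for all $R,\eps>0$.

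If alternative (i) of Proposition \ref{main} holds for $v(Rx)/R$ along a sequence $R\to\infty$, Theorem \ref{flat} shows that $v$, hence $u$, has the two-plane form. If not, there is $R_0$ such that each $R\ge R_0$ admits $R'\in[\eps_0R,R/2]$ with $E(R')\le E(R)/2$. Fix $R_1\ge R_0$ and iterate from a very large radius until reaching $[R_1,R_1/\eps_0]$. This gives $E(R_1)\le2^{-j}$, where the number of steps $j$ is as large as we wish. So $v$ is $1$-Lipschitz, a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{T3}}
We start from a homogeneous solution for two different linear operators. We then twist it along a logarithmic spiral, so that both phases solve a single equation.

No novelty is claimed for the loss of regularity with two operators. Soave and Terracini \cite{ST} showed that the exponent in the monotonicity formula drops in that setting. Fern\'andez-Real \cite{FR} constructed homogeneous solutions with non-Lipschitz Hessian for Bellman equations, which are related to two-operator problems by \cite{CDS}. The device of recovering an operator from the set of Hessians of a given function is that of Nadirashvili and Vl\u adu\c t \cite{NV}.

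It suffices to treat $n=4$. For larger $n$ one adds dummy variables, and adds the Laplacian in those variables to $\F$. Write $z=(x,y)\in\R^2\times\R^2$ and $\mathcal K=\{|y|\le|x|\}\setminus\{0\}$.

\smallskip
\emph{Step 1: the profile.} Let $\beta=\alpha/2$ and $h(t)={}_2F_1(-\beta,-\beta;1;-t)$. This function is analytic for $t>-1$, $h(0)=1$, and
$$t(1+t)h''+\big(1+(1-2\beta)t\big)h'+\beta^2h=0 .$$
Equivalently, $f(p,q)=p^\beta h(q/p)$ solves $(pf_p)_p+(qf_q)_q=0$. From the power series,
$$-h'=\beta^2\,{}_2F_1(1-\beta,1-\beta;2;-t),\qquad m:=\beta h-th'=\beta\,{}_2F_1(-\beta,1-\beta;1;-t).$$
Euler's integral formula gives, with $d\mu=\sigma^{-\beta}(1-\sigma)^{\beta-1}d\sigma$ on $(0,1)$ and $c_1,c_2>0$,
$$-h'(t)=c_1\int(1+\sigma t)^{\beta-1}(1-\sigma)\,d\mu,\qquad m(t)=c_2\int(1+\sigma t)^\beta d\mu .$$
Thus $-h'\ge c(1+t)^{\beta-1}$ for $t\ge0$, and $h$ has a unique positive zero $t_0$, which is simple. Moreover $m>0$, $m'>0$, and for $t\ge0$
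$$g(t):=\beta-\frac{tm'}m=\beta\,\frac{\int(1+\sigma t)^{\beta-1}d\mu}{\int(1+\sigma t)^\beta d\mu}\quad\text{satisfies}\quad0<g\le\beta,\quad g'<0 .$$

For $x\ne0$ let $w(z)=f(|x|^2/2,\,t_0|y|^2/2)$. It is smooth, even and homogeneous of degree $\alpha$. It is positive inside $\mathcal K$ and vanishes with nonzero gradient on $\{|x|=|y|\}$. It solves
$$\ell(D^2w)=0,\qquad\ell(M):=\operatorname{tr}M_{xx}+t_0^{-1}\operatorname{tr}M_{yy}.$$
We claim that
\be\label{emb}
\begin{array}{c}
z\mapsto D^2w(z)\text{ is an immersion},\qquad D^2w(z)\ne-D^2w(z')\text{ for all }z,z',\\
D^2w(z)=D^2w(z')\text{ only if }z'=\pm z .
\end{array}
\ee
Let $t=q/p$. The block $D^2_{xx}w=f_pI+f_{pp}\,x\otimes x$ has the eigenvalue $f_p=p^{\beta-1}m(t)>0$ on $x^\perp$, and the strictly smaller eigenvalue $(2g(t)-1)f_p$ in the direction $x$. Its trace $2gf_p$ is positive, which gives the second assertion. The ratio of the eigenvalues determines $t$, the larger one then determines $|x|$, and the eigenvectors determine $x$ up to sign. Finally $D^2_{xy}w=t_0p^{\beta-2}m'(t)\,x\otimes y$ determines $y$. These operations define smooth local left inverses of $D^2w$, and \eqref{emb} follows.

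\smallskip
\emph{Step 2: the solution.} Let $J(x,y)=(-y,x)$ and $R_\theta=e^{\theta J}$, so that $R_{\pi/2}=J$. Extend $w|_{\mathcal K}$ to a function $W$ on $\R^4$ by $W(Jz)=-W(z)$. This is an odd reflection in the variables $(|x|,|y|)$, so $W\in C^1(\R^4\setminus\{0\})$. Given a large $k$, set
$$\eps=\frac{(2-\alpha)\pi}{2\log k},\qquad Tz=R_{\eps\log|z|}z,\qquad v=W\circ T,\qquad u=v^+-k^{-1}v^- .$$
The map $T$ rotates each sphere, so $u(0)=0$ and $\sup_{B_r}u=cr^\alpha$.

Away from the origin, $\{u=0\}=F(u)$ is a smooth hypersurface on which $u_\nu^+=ku_\nu^->0$ classically, hence in the viscosity sense. At the origin no contact is possible, because $u$ takes values of both signs and of size comparable to $r^\alpha$ on $\p B_r$. It remains to find $\F$.

\smallskip
\emph{Step 3: the operator.} Let $|M|$ be the Frobenius norm. Define $\Psi(0)=0$ and
$$\Psi(M)=R_\theta MR_{-\theta},\qquad\theta=\frac\eps{\alpha-2}\log|M| .$$
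We have $D\Psi(M)N=R_\theta NR_{-\theta}+O(\eps|N|)$. So for small $\eps$, $\Psi$ is $2$-Lipschitz and $\ell\circ\Psi$ is uniformly elliptic, with constants depending only on $\alpha$. Define $H_\eps$ in a conical neighborhood of $\mathcal K$ by
$$H_\eps(Tz)=\Psi\big(D^2(w\circ T)(z)\big).$$
For $z_s=e^sR_{-\eps s}z$ we have $Tz_s=e^sTz$, and therefore
$$D^2(w\circ T)(z_s)=e^{(\alpha-2)s}R_{-\eps s}\,D^2(w\circ T)(z)\,R_{\eps s}.$$
It follows that $H_\eps$ is homogeneous of degree $\alpha-2$. It is even, and $H_\eps=D^2w+O(\eps)$ in $C^1$ on a neighborhood of $\mathcal K\cap\p B_1$. Consider the cone
$$\mathcal C=H_\eps(\mathcal K)\cup\big(-H_\eps(\mathcal K)\big)\cup\{0\}.$$

If $u(z)>0$, then $\Psi(D^2u(z))=H_\eps(Tz)\in\mathcal C$. The negative phase consists of the corresponding points $Jz$. Since $T$ commutes with $J$, we have $D^2u(Jz)=-k^{-1}JD^2u(z)J^{-1}$. By the choice of $\eps$, dividing $M$ by $k$ increases $\theta$ by $\pi/2$. As $J^2=-I$, we get $\Psi(D^2u(Jz))=-k^{-1}H_\eps(Tz)$. Thus
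\be\label{incone}
\Psi(D^2u)\in\mathcal C\quad\text{in }\{u\ne0\}.
\ee

We claim that, with $C$ depending only on $\alpha$,
\be\label{small}
|\ell(M)-\ell(N)|\le C\eps|M-N|\quad\text{for }M,N\in\mathcal C .
\ee
By homogeneity and symmetry we may take $M=H_\eps(z)$ with $|z|=1$. Since $\ell(D^2w)=0$, we have $|\ell(N)|\le C\eps|N|$ on $\mathcal C$. This proves \eqref{small} when $|M-N|\ge c_0$, for any fixed $c_0>0$. Suppose $|M-N|<c_0$, with $c_0$ and $\eps$ small. By \eqref{emb} and compactness, $N=H_\eps(z')$ with $z'$ close to $z$. The immersion property then gives $|z-z'|\le C|M-N|$. Since $|\nabla(\ell\circ H_\eps)|\le C\eps$ near $z$, \eqref{small} follows.

By \eqref{small}, the function $\ell_\eps(M)=\inf_{N\in\mathcal C}\big(\ell(N)+C\eps|M-N|\big)$ is $C\eps$-Lipschitz on all symmetric matrices and agrees with $\ell$ on $\mathcal C$. Set
$$\F=(\ell-\ell_\eps)\circ\Psi .$$
For large $k$, this operator is uniformly elliptic with constants depending only on $\alpha$, and $\F(0)=0$. By \eqref{incone}, $\F(D^2u)=0$ classically in $\{u\ne0\}$. This completes the proof. \qed

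\end{document}
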